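\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{teorema}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\W}{\mathbb W}
\newcommand{\M}{\mathsf M}
\newcommand{\rr}{\mathfrak r}
\newcommand{\la}{\lambda}
\newcommand{\ymin}{y_{\min}}
\newcommand{\one}{\mathbf 1}
\newcommand{\const}{\mathrm{const}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Infinite Pickrell measures for all $\beta$]{The ergodic decomposition of infinite Pickrell and Hua--Pickrell measures for all $\beta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

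\begin{abstract}
Bufetov found the ergodic decomposition of infinite Pickrell measures on complex matrices. We find it for real, complex and quaternionic matrices and, in terms of interlacing arrays, for every $\beta>0$. The decomposing measure has an explicit density with respect to the product of a finite-dimensional Lebesgue measure and the hard edge $\beta$-process. The same formula solves the problem of Borodin and Olshanski on Hua--Pickrell measures for all complex values of the parameter and all $\beta$. We also answer Bufetov's question on the maximal particle, with explicit constants at both ends. In particular, we determine the constant in the large gap asymptotics at the hard edge for all $\beta$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Informal outline of the main results}
Let $\F$ be $\R$, $\C$ or $\mathbb H$, and put $\beta=2\theta=\dim_\R\F$. The Pickrell measure $\mu^{(s)}$, $s\in\R$, is the measure on infinite matrices over $\F$ whose $n\times n$ corner is distributed, for all large $n$, according to
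\begin{equation}\label{pickrell}
\const_{n,s}\det(1+z^*z)^{-\theta(2n+s)}\,dz .
\end{equation}
It is invariant under left and right multiplication by the infinite orthogonal, unitary or symplectic group, and it is infinite when $s\le-1$.

For $\F=\C$, Bufetov \cite[Theorem 1.11]{B1} proved that the ergodic components of $\mu^{(s)}$ have no Gaussian part, and that their parameters $x_1>x_2>\dots>0$ are distributed according to an infinite determinantal measure. The determinantal formalism is special to $\beta=2$. We replace it by a recursion in $s$. In the variables $y_i=1/x_i$, the decomposing measures satisfy
\[
d\B^{(s)}(y_1,y_2,\dots)=c_s\,y_1^{\theta(s+1)-1}\prod_{i\ge2}\Bigl(1-\frac{y_1}{y_i}\Bigr)^{2\theta}\one_{\{y_1<y_2\}}\,dy_1\,d\B^{(s+2)}(y_2,y_3,\dots).
\]
Finitely many steps lead to a parameter larger than $-1$, where the measure is a multiple of the hard edge process of Ram\'irez and Rider. We obtain three results.

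\begin{enumerate}
\item \emph{Pickrell measures.} The ergodic decomposition is found for all three fields, and for the $\beta$-analogue with any $\beta>0$, at every real $s$.
\item \emph{Hua--Pickrell measures.} A recursion of the same form gives the decomposition for every $\beta>0$ and every complex $s$. The Gaussian parameter vanishes, and the asymptotic trace is the principal value sum of the asymptotic eigenvalues. For non-real $s$, the principal value formula and the description of the infinite measures are new even when $\beta=2$.
\item \emph{The maximal particle.} We find the asymptotics of $\B^{(s)}(x_1<R)$ as $R\to\infty$ and as $R\to0$, including the constants. This answers the Question in \cite[\S1.10]{B1}, for all $\beta$.
\end{enumerate}

\subsection{Historical remarks}
The measures \eqref{pickrell} over $\C$ are due to Pickrell \cite{P}; for the other classical series see Neretin \cite{N}. Borodin and Olshanski \cite{BO} studied the Hua--Pickrell measures on complex Hermitian matrices, which depend on $s\in\C$. They identified the point process in the finite case and asked for the decomposition in the infinite case. Bufetov \cite{B1,B3} solved this problem for complex Pickrell measures. Qiu \cite{Q} solved it for Hua--Pickrell measures with $\beta=2$ and real $s$. For non-real $s$ he proved that the Gaussian parameter of the finite measures vanishes, and left the rest open. Assiotis \cite{A1} treated finite complex inverse Wishart measures.

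For general $\beta$, Assiotis and Najnudel \cite{AN} classified the coherent probability measures on interlacing arrays, and we rely on their theorem. The limiting point processes in the finite case were described by Ram\'irez and Rider \cite{RR} and by Li and Valk\'o \cite{LV}. The principal value product for the associated entire function was obtained by Valk\'o and Vir\'ag \cite{VV} for $s=0$ and by Assiotis and Najnudel \cite{AN2} for real $s>0$. The use of the Cartwright class for this purpose comes from \cite{VV}. It is classical that removing a particle from a finite ensemble shifts its parameter. In \cite{AN2} this fact gives the correlation functions of $\mathrm{Sine}_\beta$, by a formula close to our Proposition \ref{campbell}.

For $s>-1$, the limit $R\to0$ is the large gap problem at the hard edge. For $\beta=2$ its constant was conjectured by Tracy and Widom \cite{TW} and established by Ehrhardt \cite{E} and by Deift, Krasovsky and Vasilevska \cite{DKV}. For general $\beta$, Ram\'irez, Rider and Zeitouni \cite{RRZ} found the asymptotics up to an undetermined constant. Forrester \cite{F} computed the constant when $\theta(s+1)$ is a positive integer. In general he conjectured that it is given by the Barnes double gamma function, also when the gap contains a fixed number of particles. We know of no earlier determination of these constants for all $\beta$ and $s$. As in \cite{F}, we write the gap probability as an exponential moment of a linear statistic. We then control this moment down to the microscopic scale by loop equations, in the spirit of \cite{J,BMP}.

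\subsection{Organization of the paper}
The rest of the Introduction gives the definitions and the statements. Section 2 extends the decomposition theorem of \cite{AN} to our sigma-finite measures. Section 3 proves the recursion. Section 4 shows that the configuration determines the remaining parameters, and completes the proofs of Theorems \ref{main} and \ref{matrix}. Section 5 treats the maximal particle. The measures themselves are constructed in the Appendix.

\subsection{Coherent measures on interlacing arrays}
From now on $\theta=\beta/2$ is any positive number. Put
\[
\W_n=\{\la_1\ge\dots\ge\la_n\}\subset\R^n,\qquad \Delta(\la)=\prod_{i<j}|\la_i-\la_j|,\qquad p_k(\la)=\sum_i\la_i^k .
\]
For $\la\in\W_{n+1}$, let $\Lambda(\la,d\kappa)$ be the law of the zeros $\kappa\in\W_n$ of $\sum_j\alpha_j\prod_{i\ne j}(z-\la_i)$, where $\alpha$ has the Dirichlet distribution with all parameters $\theta$. If the $\la_i$ are distinct, this is the Dixon--Anderson distribution
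\begin{equation}\label{DA}
\frac{\Gamma(\theta(n+1))}{\Gamma(\theta)^{n+1}}\,\Delta(\la)^{1-2\theta}\Delta(\kappa)\prod_{i,j}|\la_i-\kappa_j|^{\theta-1}\,d\kappa
\end{equation}
on the set of $\kappa$ interlacing $\la$.

A measure $\M$ on arrays $(\la^{(n)})\in\prod_{n\ge1}\W_n$ is \emph{coherent} if, for all large $n$, its projection $\M_n$ to $\W_n$ is finite on compact sets, and its projection to the first $n$ rows is
\[
\M_n(d\la^{(n)})\,\Lambda(\la^{(n)},d\la^{(n-1)})\cdots\Lambda(\la^{(2)},d\la^{(1)}).
\]
For $\beta=1,2,4$, passing to the spectra of the corners identifies conjugation-invariant probability measures on infinite self-adjoint matrices over $\F$ with coherent probability measures \cite[Proposition 1.7]{AN}.

We consider two families. Each is specified by a weight $w_{n,s}$, and comes with a step $\epsilon$ and a function $\rho_s$ on $\R^*=\R\setminus\{0\}$.

\smallskip
\noindent\textbf{Case (P).} Here $s\in\R$, $\epsilon=2$, $b=\theta(s+1)-1$, and
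\[
w_{n,s}(l)=l^{-\theta(s+2n-1)-1}e^{-\theta/l}\,\one_{\{l>0\}},\qquad \rho_s(y)=y^{b}\,\one_{\{y>0\}}.
\]
This is the inverse Wishart weight. Theorem \ref{matrix} relates it to \eqref{pickrell}.

\smallskip
\noindent\textbf{Case (H).} Here $s\in\C$, $\epsilon=\theta$, and
\[
w_{n,s}(l)=(1+il)^{-s-\theta(n-1)-1}(1-il)^{-\bar s-\theta(n-1)-1},\qquad
\rho_s(y)=|y|^{2\Re s}e^{\pi\Im s\,\sgn y}.
\]
This is the Hua--Pickrell weight. In both cases
\begin{equation}\label{shift}
w_{n,s}=w_{n-1,s+\epsilon},\qquad \rho_{s+\epsilon}(y)=|y|^{2\theta}\rho_s(y).
\end{equation}

Let $\Gamma_2$ be the Barnes double gamma function with periods $1,\theta$. Thus $\log\Gamma_2(z)$ is the derivative at $w=0$ of the continuation of $\sum_{j,l\ge0}(z+j+\theta l)^{-w}$. We use two of its properties \cite{Ru}, the second as $z\to+\infty$:
\begin{equation}\label{barnes}
\Gamma_2(z+\theta)=\frac{\sqrt{2\pi}}{\Gamma(z)}\Gamma_2(z),\qquad
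(\log\Gamma_2)'(z)=\frac z\theta-\frac{2z-1-\theta}{2\theta}\log z+O(z^{-1}).
\end{equation}
In case (P) set, for $s+n+1>0$,
\begin{equation}\label{ZP}
Z_n(s)=\theta^{-\theta n(s+n)}\frac{(2\pi)^{n/2}}{\Gamma_2(\theta(s+n+1))}\prod_{j=1}^n\frac{\Gamma(\theta j)}{\Gamma(\theta)} .
\end{equation}
In case (H) fix any positive numbers $Z_n(s)$, defined for $2\Re s+\theta n+1>0$, with
\begin{equation}\label{ZH}
\frac{Z_{n+1}(s)}{Z_n(s)}=\frac{\Gamma(\theta(n+1))}{\Gamma(\theta)}\cdot\frac{\pi\,4^{-\Re s-\theta n}\,\Gamma(2\Re s+\theta n+1)}{|\Gamma(s+\theta n+1)|^2}.
\end{equation}

\begin{proposition}\label{consis}
In both cases there is a unique coherent measure $\M^{(s)}$ such that, for all large $n$,
\[
\M_n^{(s)}=Z_n(s)^{-1}\Delta(\la)^{2\theta}\prod_{i=1}^n w_{n,s}(\la_i)\,d\la .
\]
It is finite exactly when $s>-1$ in case (P), with mass $\Gamma_2(\theta(s+1))$, and exactly when $\Re s>-1/2$ in case (H). Almost everywhere,
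\[
\sup_n n^{-2}\bigl(p_1(\la^{(n)})^2+p_2(\la^{(n)})\bigr)<\infty .
\]
In case (H) with $\Re s>1/2$, we also have $\sup_n n^{-2}\int p_2\,d\M^{(s)}_n<\infty$.
\end{proposition}

\subsection{Classification of extreme measures}
Let $\Omega$ be the set of triples $\omega=(X,\gamma,\delta)$, where $X$ is a multiset in $\R^*$, $\gamma\in\R$, and $\sum_{x\in X}x^2\le\delta<\infty$. List the positive and the negative particles of $X$ in order of decreasing modulus, padding with zeros. Convergence in $\Omega$ means convergence of $\gamma$, of $\delta$ and of each term of the two lists. Put
\[
\|\omega\|=\gamma^2+\delta,\qquad \ymin(\omega)=\min_{x\in X}|x|^{-1}\in(0,\infty].
\]
The sets $\{\|\omega\|\le K\}$ are compact. Adding a particle is denoted by
\[
\omega\oplus x=(X\cup\{x\},\gamma+x,\delta+x^2),
\]
and removing one by $\omega\ominus x$. Following \cite{OV,A2}, introduce the entire function
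\[
\zeta_\omega(y)=e^{-\gamma y-\delta y^2/2}\prod_{x\in X}(1-xy)e^{xy+x^2y^2/2}.
\]
It is jointly continuous in $(\omega,y)$, because the $i$-th particle of either list has modulus at most $\sqrt{\delta/i}$.

A finite vector $x$ defines the point $[x]=(\{x_i:x_i\neq0\},p_1(x),p_2(x))$ of $\Omega$, and $\zeta_{[x]}(y)=\prod_i(1-x_iy)$. For an array put $\rr_n=[\la^{(n)}/n]$. We use the following result \cite[Theorems 1.13, 1.16 and Section 3]{AN}, which for $\beta=2$ goes back to Pickrell and to \cite{OV,BO}.

\begin{teorema}[Assiotis--Najnudel]
The extreme coherent probability measures form a measurable family $\eta_\omega$, $\omega\in\Omega$. Under $\eta_\omega$ we have $\rr_n\to\omega$ almost surely, and the variables $p_1(\la^{(n)})-p_1(\la^{(n-1)})$ are independent, with characteristic function
\begin{equation}\label{diag}
e^{i\gamma t-(\delta-\sum x^2)t^2/(2\theta)}\prod_{x\in X}e^{-ixt}(1-ixt/\theta)^{-\theta}.
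\end{equation}
For every finite coherent measure $\M$, the limit $\rr_\infty=\lim\rr_n$ exists almost everywhere, and $\M=\int\eta_\omega\,d(\rr_\infty)_*\M(\omega)$.
\end{teorema}

Let $\Omega^0$ be the set of $\omega$ such that $X$ is infinite, has no multiple particles, and
\[
\delta=\sum_{x\in X}x^2,\qquad \gamma=\lim_{r\downarrow0}\sum_{x\in X,\ |x|>r}x .
\]
A point of $\Omega^0$ is determined by $X$, and for such a point $\zeta_\omega(y)=\lim_{r\downarrow0}\prod_{|x|>r}(1-xy)$.

\subsection{Formulation of the main result}

\begin{theorem}\label{main}
Let $\theta>0$. Take any $s\in\R$ in case (P), or any $s\in\C$ in case (H). There is a unique measure $\B^{(s)}$ on $\Omega$ with $\M^{(s)}=\int\eta_\omega\,d\B^{(s)}(\omega)$. It is finite on compact sets and has the following properties.
\begin{enumerate}
\item $\B^{(s)}(\Omega\setminus\Omega^0)=0$. In case (P) all particles are positive.
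\item For every $k\ge1$, the measure $\B^{(s)}$ is the image of
\begin{equation}\label{formula}
C_{k,s}\,\Delta(y)^{2\theta}\prod_{j=1}^k\rho_s(y_j)|\zeta_\omega(y_j)|^{2\theta}\;\one_{\{|y_1|<\dots<|y_k|<\ymin(\omega)\}}\,dy\;d\B^{(s+k\epsilon)}(\omega)
\end{equation}
under the map $(y,\omega)\mapsto\omega\oplus y_1^{-1}\oplus\dots\oplus y_k^{-1}$. Here $C_{k,s}$ is a positive constant. In case (P),
\[
C_{k,s}=\Bigl(\frac{\Gamma(\theta)}{2\pi}\Bigr)^k\theta^{2\theta k(s+k)} .
\]
\item If $\B^{(s)}$ is finite, then after normalization $\{1/x:x\in X\}$ is, in case (P), the hard edge process of \cite{RR} with parameters $(\beta,s)$. In case (H), $\{-2/x:x\in X\}$ is the process $\mathrm{HP}_{\beta,s}$ of \cite{LV}.
\end{enumerate}
\end{theorem}

The measure $\B^{(s+k\epsilon)}$ is finite for large $k$, so these statements describe $\B^{(s)}$ completely. Statement (3) only recalls the known finite-dimensional limits.

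\subsection{Invariant measures on spaces of infinite matrices}
Let $2\theta=\dim_\R\F$. The determinant of a self-adjoint $n\times n$ matrix means the product of its $n$ eigenvalues. For a summable sequence $X=(x_k)$ of positive numbers, let $\nu_X$ be the law of the matrix
\begin{equation}\label{nuX}
z_{ij}=\sum_k\sqrt{x_k}\;v_i^{(k)}\overline{w_j^{(k)}},
\end{equation}
where all $v_i^{(k)},w_j^{(k)}$ are independent standard Gaussian variables in $\F$, with $\E|v_i^{(k)}|^2=1$. Let $\eta^\F_\omega$ be the ergodic measure on self-adjoint matrices that corresponds to $\eta_\omega$.

\begin{theorem}\label{matrix}
Let $\F=\R$, $\C$ or $\mathbb H$.
\begin{enumerate}
\item The measures $\nu_X$ are bi-invariant, ergodic and pairwise distinct. For every $s\in\R$, the ergodic decomposition of the Pickrell measure \eqref{pickrell} is, up to a constant factor,
\[
\mu^{(s)}=\int\nu_X\,d\B^{(s)},
\]
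with $\B^{(s)}$ from case (P).
\item For every $s\in\C$, the Hua--Pickrell measure on infinite self-adjoint matrices, whose large corners are distributed as $\const\cdot\det w_{n,s}(S)\,dS$, has the ergodic decomposition $\int\eta^\F_\omega\,d\B^{(s)}$, with $\B^{(s)}$ from case (H).
\end{enumerate}
\end{theorem}

{\bf Remark.} For $\F=\C$, uniqueness of the decomposition shows that $\B^{(s)}$ in case (P) is the modified infinite Bessel point process of \cite{B1}. So \eqref{formula} is a new formula for that process. Our proofs use no determinantal structure, and we do not rederive it.

\subsection{The maximal particle}
In case (P) put
\[
\Phi_s(R)=\B^{(s)}(\max X<R),
\]
with the normalization \eqref{ZP}. Recall that $b=\theta(s+1)-1$. For $k\ge0$ put
\[
I_k=\prod_{j=0}^{k-1}\frac{\Gamma(\theta(1-s-2k+j))\,\Gamma(1+\theta j)\,\Gamma(\theta(j+1))}{\Gamma(1+\theta(j-s-k))\,\Gamma(\theta)} .
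\]

\begin{theorem}\label{max}
Let $\theta>0$ and $s\in\R$. Then $0<\Phi_s(R)<\infty$ for all $R>0$, and the following asymptotics hold.
\begin{enumerate}
\item As $R\to0$,
\[
\Phi_s(R)=\Gamma_2(1)\,\theta^{-bs/2}\,2^{-b(b+\theta-1)/(2\theta)}\,R^{bs/4}\exp\Bigl(-\frac\theta R+\frac{2b}{\sqrt R}\Bigr)\bigl(1+O(R^{1/4})\bigr).
\]
\item Let $s\le-1$, and define the integer $k\ge1$ by $-1<s+2k\le1$. As $R\to\infty$,
\[
\Phi_s(R)\sim C_{k,s}\,\Gamma_2(\theta(s+2k+1))\,R^{-\theta k(s+k)}\times
\begin{cases}I_k,& s+2k<1,\\ I_{k-1}\log R,& s+2k=1.\end{cases}
\]
\item Let $s>-1$ and $k\ge1$. As $R\to0$, the $\B^{(s)}$-measure of the event that exactly $k$ particles exceed $R$ is asymptotic to
\[
(2\pi)^{-k}\Bigl(\frac{\theta}{2\sqrt R}\Bigr)^{\theta k(s+k)}\prod_{j=1}^k\Gamma(\theta j)\Gamma(\theta(s+j))\cdot\Phi_{s+2k}(R).
\]
\end{enumerate}
\end{theorem}

{\bf Remark.} For $s>-1$, division by the total mass shows that the constant left undetermined in \cite{RRZ} is
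\[
\theta^{-bs/2}\,2^{-b(b+\theta-1)/(2\theta)}\,\frac{\Gamma_2(1)}{\Gamma_2(1+b)} .
\]
At $\theta=1$ it equals $2^{-s^2/2}(2\pi)^{-s/2}G(1+s)$, where $G$ is the Barnes function. After the change of variable $y=4/x$, this is the constant of \cite{TW,E,DKV}.

\section{Decomposition of sigma-finite coherent measures}

For complex matrices, finiteness of ergodic components is a theorem of Bufetov \cite{B0}, and an approximation statement similar to the one below is proved in \cite{B3}. For general $\theta$ a second moment bound suffices.

\begin{proposition}\label{decomp}
Let $\M$ be coherent, with $\sup_n\|\rr_n\|<\infty$ almost everywhere. Then $\rr_\infty=\lim\rr_n$ exists almost everywhere, and $\B=(\rr_\infty)_*\M$ is the unique measure with $\M=\int\eta_\omega\,d\B$. It is finite on compact sets, and
\[
\int f(\rr_n)\,d\M\to\int f\,d\B\qquad\text{for all } f\in C_c(\Omega).
\]
The same convergence holds with $\rr_n$ replaced by $[\la^{(n-1)}/n]$.
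\end{proposition}

\begin{proof}
For $N\ge2$ put
\[
m_N=\frac{p_1(\la^{(N)})}N,\qquad v_N=\frac{p_2(\la^{(N)})-Nm_N^2}{N(N-1)}.
\]
Condition on $\la^{(N)}$, where $N\ge3$. The mean of $\prod_j(z-\la_j^{(N-1)})$ is $N^{-1}$ times the derivative of $\prod_i(z-\la_i^{(N)})$. Comparing the two subleading coefficients shows that $m_{N-1}$ and $m_{N-1}^2-v_{N-1}$ have means $m_N$ and $m_N^2-v_N$. Also $p_1(\la^{(N-1)})=p_1(\la^{(N)})-\sum_j\alpha_j\la^{(N)}_j$, so $m_{N-1}$ has variance $v_N/((N-1)(\theta N+1))$. Therefore
\[
\E\bigl[m_{N-1}^2+v_{N-1}\mid\la^{(N)}\bigr]\le(1+CN^{-2})(m_N^2+v_N).
\]
Fix $n_0\ge2$ such that $\M_{n_0}$ is finite on compact sets. Iteration gives
\[
\E\bigl[p_2(\la^{(n_0)})\mid\la^{(N)}\bigr]\le C\|\rr_N\|\qquad(N\ge n_0).
\]
The set $B_L=\{p_2(\la^{(n_0)})\le L\}$ has finite measure. On $\{\|\rr_N\|\le K\}$ its conditional probability is at least $1-CK/L$. Hence, uniformly in $N$,
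\begin{equation}\label{tight}
\M(\|\rr_N\|\le K)\le2\M(B_{2CK}),\qquad \M\bigl(\{\|\rr_N\|\le K\}\setminus B_L\bigr)\le C_K/L .
\end{equation}

By Fatou's lemma, $A_K=\{\limsup\|\rr_n\|<K\}$ has finite measure. This set does not depend on any finite number of rows, so $\M|_{A_K}$ is coherent. Apply the Assiotis--Najnudel theorem to $\M|_{A_K}$ and let $K\to\infty$. This gives the existence of $\rr_\infty$, the decomposition, and local finiteness. Uniqueness follows because $\rr_\infty=\omega$ holds $\eta_\omega$-almost surely.

For $f\in C_c(\Omega)$, the integrals of $f(\rr_n)$ over $B_L$ converge by bounded convergence. By \eqref{tight}, the integrals over the complement are $O(1/L)$ uniformly in $n$. The same argument applies to $[\la^{(n-1)}/n]$.
\end{proof}

By Proposition \ref{consis}, this applies to $\M^{(s)}$ and defines $\B^{(s)}$. We write $\B_n^{(s)}$ and $\widetilde\B_n^{(s)}$ for the images of $\M^{(s)}$ under $\rr_n$ and under $[\la^{(n-1)}/n]$.

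\section{The recursion}

\subsection{Removing one particle}
Single out one coordinate $l=n/y$ in $\M_n^{(s)}$, and call the others $\kappa$. Its interaction with them is
\[
\prod_j|l-\kappa_j|^{2\theta}=|l|^{2\theta(n-1)}|\zeta_{[\kappa/n]}(y)|^{2\theta}.
\]
By \eqref{shift}, the remaining factors form $\M_{n-1}^{(s+\epsilon)}$. So for every Borel $F\ge0$ on $\R^*\times\Omega$,
\begin{multline}\label{finiteC}
\int\sum_{x\in X}F(x^{-1},\omega\ominus x)\,d\B_n^{(s)}(\omega)\\
=c_{n,s}\iint F(y,\omega)\,\rho_s(y)e_n(y)\,|\zeta_\omega(y)|^{2\theta}\,dy\,d\widetilde\B_n^{(s+\epsilon)}(\omega).
\end{multline}
In case (P),
\[
e_n(y)=e^{-\theta y/n},\qquad c_{n,s}=n^{-\theta(s+1)}\frac{Z_{n-1}(s+2)}{Z_n(s)}=\frac{\Gamma(\theta)}{2\pi}\Bigl(\frac\theta n\Bigr)^{\theta(s+1)}\frac{\Gamma(\theta(s+n+1))}{\Gamma(\theta n)} .
\]
In case (H),
\begin{gather*}
e_n(y)=(1+y^2/n^2)^{-\Re s-\theta(n-1)-1}e^{-2\Im s\arctan(y/n)},\\
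c_{n,s}=n^{-2\Re s-1}\frac{Z_{n-1}(s+\theta)}{Z_n(s)}=\const\cdot n^{-2\Re s-1}\frac{\Gamma(2\Re s+\theta n+1)}{\Gamma(\theta n)},
\end{gather*}
the last equality by \eqref{ZH}. In both cases $e_n\to1$ locally uniformly, $\rho_se_n\le C\rho_s$ for large $n$, and $c_{n,s}\to c_s\in(0,\infty)$. In case (P), $c_s=\Gamma(\theta)\theta^{2\theta(s+1)}/(2\pi)$.

\begin{proposition}\label{campbell}
For all $s$ and all Borel $F\ge0$,
\begin{equation}\label{limitC}
\int\sum_{x\in X}F(x^{-1},\omega\ominus x)\,d\B^{(s)}(\omega)=c_s\iint F(y,\omega)\,\rho_s(y)|\zeta_\omega(y)|^{2\theta}\,dy\,d\B^{(s+\epsilon)}(\omega).
\end{equation}
\end{proposition}

\begin{proof}
Let $F\in C_c(\R^*\times\Omega)$. The sum on the left of \eqref{finiteC} is a continuous compactly supported function of $\omega$. The $y$-integral on the right is supported in a fixed compact subset of $\Omega$ and converges uniformly to a continuous function. Proposition \ref{decomp} therefore gives \eqref{limitC} for such $F$. Both sides of \eqref{limitC} are integrals against Radon measures on $\R^*\times\Omega$, so the identity holds for all Borel $F\ge0$.
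\end{proof}

Since the right-hand side involves Lebesgue measure in $y$, almost every configuration has particles of pairwise distinct moduli, and avoids any prescribed point.

\subsection{The configuration is infinite}

\begin{lemma}\label{nonempty}
For all $s$ we have $\B^{(s)}(X=\emptyset)=0$.
\end{lemma}

\begin{proof}
If $X=\emptyset$ and $\delta=0$, then $\eta_\omega$ is concentrated on the constant array with entries $\gamma$. Indeed, the point mass at that array is coherent and has limit point $\omega$. Constant arrays are $\M^{(s)}$-null, since $\M^{(s)}_n$ has a density.

For $K\ge1$ and $T\ge\sqrt K$, consider the open set
\[
U=\{\|\omega\|<K,\ \delta>2/K,\ \ymin(\omega)>T\}.
\]
Apply \eqref{finiteC} to
\begin{equation}\label{largest}
F(y,\omega)=f(\omega\oplus y^{-1})\,\one_{\{|y|<\ymin(\omega)\}}
\end{equation}
with $f=\one_U$. The left-hand side is $\B_n^{(s)}(U)$. Where $F\ne0$, we have $|y|>T$, and the reduced point $\omega$ satisfies $\delta>1/K$, $|\gamma|\le2\sqrt K$ and $\|\omega\|\le5K$. The inequality $1-t\le e^{-t-t^2/4}$, valid for $|t|\le1$, then gives
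\[
|\zeta_\omega(y)|\le\exp\bigl(2\sqrt K|y|-y^2/(4K)\bigr).
\]
By \eqref{tight}, the masses $\widetilde\B_n^{(s+\epsilon)}(\|\omega\|\le5K)$ are bounded. Consequently
\[
\B^{(s)}(U)\le\liminf_n\B_n^{(s)}(U)\le C_K\int_{|y|>T}\rho_s(y)\,e^{4\theta\sqrt K|y|-\theta y^2/(2K)}\,dy .
\]
Let $T\to\infty$ and then $K\to\infty$. We get $\B^{(s)}(X=\emptyset,\ \delta>0)=0$.
\end{proof}

Now use \eqref{largest} in \eqref{limitC}, with an arbitrary Borel $f\ge0$. By Lemma \ref{nonempty}, the left-hand side is $\int f\,d\B^{(s)}$. This is statement (2) of Theorem \ref{main} for $k=1$. The general case follows by induction, with $C_{k,s}=\prod_{j=0}^{k-1}c_{s+j\epsilon}$, from the identities
\[
\zeta_{\omega\oplus1/y'}(y)=(1-y/y')\,\zeta_\omega(y),\qquad |1-y/y'|^{2\theta}\rho_{s+\epsilon}(y')=|y-y'|^{2\theta}\rho_s(y').
\]
In particular, $X$ is infinite almost everywhere.

\section{The parameters $\gamma$ and $\delta$}

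The conditions on $\gamma$ and $\delta$ in the definition of $\Omega^0$ are preserved when a particle is added. By \eqref{formula}, it suffices to verify them for large $\Re s$, where the measures are finite.

\subsection{Case (P)}
Let $t>0$ and $b\in\R$, or let $t=0$ and $b>-1$. Write $\E_t$ for the expectation under the probability density on $(0,\infty)^n$ proportional to
\begin{equation}\label{tilt}
\Delta(u)^{2\theta}\prod_i(u_i+t)^be^{-\theta u_i}.
\end{equation}
For $z>0$ put
\[
q_i=\frac z{u_i+z},\qquad Q=Q(z)=\sum_i q_i,\qquad Y=\sum_i q_i(1-q_i).
\]

\begin{lemma}\label{loop}
For every polynomial $\varphi$,
\begin{multline*}
\E_t\Bigl[\varphi(Q)\Bigl(\theta(Q^2+zQ-nz)+(1-\theta)(Q-Y)+b\sum_i\frac{u_iq_i}{u_i+t}\Bigr)\Bigr]\\
=\E_t\Bigl[\varphi'(Q)\sum_i q_i^2(1-q_i)\Bigr].
\end{multline*}
\end{lemma}

\begin{proof}
Integrate by parts along $\sum_i v(u_i)\partial_i$, where $v(u)=zu/(u+z)$. There are no boundary terms, since $v(0)=0$ and the density vanishes on the diagonals. It remains to use
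\[
v(u_i)=z(1-q_i),\qquad v'(u_i)=q_i^2,\qquad \frac{v(u_i)-v(u_j)}{u_i-u_j}=q_iq_j,\qquad \partial_iQ=-\frac{q_i^2}z.\qedhere
\]
\end{proof}

Note that $Q-Y$ and both sums in the lemma lie in $[0,Q]$.

Let $s>-1$. Under the normalized measure $\M_n^{(s)}$, the variables $u_i=1/\la_i$ have the density \eqref{tilt} with $t=0$. Take $\varphi=1$ and $z=T/n$, where $T\ge1$. We get $\E_0Q^2\le T+C\,\E_0Q$, and so $\E_0Q\le C\sqrt T$. In terms of $x_i=\la_i/n$ we have $Q=\sum_i Tx_i/(1+Tx_i)$. Thus
\[
\E_0\sum_{x_i\le1/T}x_i\le CT^{-1/2}
\]
uniformly in $n$. The particles larger than $1/T$ converge as $n\to\infty$. By Fatou's lemma, the nonnegative quantity $\gamma-\sum_{x\in X}x$ therefore has mean at most $CT^{-1/2}$. Similarly, $\delta-\sum_{x\in X}x^2\le\gamma/T$. Letting $T\to\infty$ proves both conditions.

\subsection{Case (H)}
An entire function $f$ belongs to the Cartwright class if it has exponential type and $\int_\R(1+y^2)^{-1}\log^+|f(y)|\,dy<\infty$. We use the Cartwright--Levinson theorem \cite[Lecture 17]{L}. If such a function has $f(0)=1$ and zeros $a_j$, then $\sum_{|a_j|<r}a_j^{-1}$ converges as $r\to\infty$, and
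\begin{equation}\label{cart}
f(z)=e^{icz}\lim_{r\to\infty}\prod_{|a_j|<r}(1-z/a_j)\qquad\text{for some } c\in\R .
\end{equation}

Let $\Re s>1/2$, and work under the normalized measure $\M^{(s+\theta)}$. The polynomials $P_n=\zeta_{[\la^{(n-1)}/n]}$ converge almost surely, and locally uniformly, to $\zeta=\zeta_{\rr_\infty}$. We show that $\zeta$ is in the Cartwright class. Put
\[
a_n=\frac{\Re s+\theta(n-1)+1}{2\theta},\qquad h_n(y)=\frac{|P_n(y)|}{(1+y^2/n^2)^{a_n}},\qquad H_n=\int_\R\frac{\log^+h_n(y)}{1+y^2}\,dy .
\]
Take $F=y^{-2}$ in \eqref{finiteC}. The left-hand side is bounded by Proposition \ref{consis}, and hence
\[
\sup_n\E\int_{|y|\ge1}y^{-2}h_n(y)^{2\theta}\,dy<\infty .
\]
The $P_n$ are almost surely bounded on $[-1,1]$. By Fatou's lemma, $H=\liminf H_n<\infty$ almost surely. Since $h_n\to|\zeta|$, Fatou's lemma also gives $\int(1+y^2)^{-1}\log^+|\zeta|\,dy\le H$.

In the upper half-plane, $\log|P_n(z)|-2a_n\log|1-iz/n|$ is the Poisson integral of $\log h_n$. For $r\ge1$ and $|u|\le r$, the Poisson kernel at $u+ir$ is at most $r/(1+y^2)$. As $a_n=O(n)$, it follows that
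\[
\log|P_n(u+ir)|\le r(H_n+C).
\]
The zeros of $P_n$ are real, so $|P_n(u+iv)|\le|P_n(u+ir)|$ for $|v|\le r$. In the limit, $\log|\zeta(z)|\le(H+C)\max(1,|z|)$. Thus $\zeta$ is in the Cartwright class.

It follows that $\gamma'=\lim_{r\downarrow0}\sum_{|x|>r}x$ exists. Comparing \eqref{cart} with the definition of $\zeta_\omega$ gives
\[
-\gamma z-\tfrac12\Bigl(\delta-\sum_{x\in X}x^2\Bigr)z^2=icz-\gamma'z .
\]
Hence $\delta=\sum x^2$, $c=0$ and $\gamma=\gamma'$.

\subsection{Proof of Theorem \ref{main}}
Only statement (3) remains. In case (P), the $1/\la^{(n)}_i$ form the Laguerre ensemble with weight $u^{\theta(s+1)-1}e^{-\theta u}$. The points $n/\la_i^{(n)}$ converge in law to the hard edge process \cite{RR}. In case (H), the substitution $\la=-\cot(\phi/2)$ gives the circular Jacobi ensemble with parameter $s$, and the points $n\phi_i$ converge in law to $\mathrm{HP}_{\beta,s}$ \cite{LV}. Since $\rr_n\to\rr_\infty$ almost surely, these limits are $\{1/x\}$ and $\{-2/x\}$. \qed

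\subsection{Proof of Theorem \ref{matrix}}
In both cases $\int\eta_\omega^\F\,d\B^{(s)}$ is conjugation-invariant, and the spectrum of its $n\times n$ corner is distributed according to $\M_n^{(s)}$. By the Weyl integration formula, the corner itself is distributed as $\const\cdot\det w_{n,s}(S)\,dS$. This proves (2).

Consider case (P), and let $\omega\in\Omega^0$ have positive particles $X=(x_k)$. The matrix $S=\sum_kx_kw^{(k)}w^{(k)*}$ has an invariant law, and its diagonal entries are independent with characteristic function \eqref{diag}. The Fourier transform of an invariant law is determined by the law of the diagonal. So $S$ has law $\eta^\F_\omega$.

Given the $w^{(k)}$, the rows of \eqref{nuX} are independent Gaussian vectors with covariance $S$. Therefore, under $\int\nu_X\,d\B^{(s)}$, the $n\times n$ corner has density
\[
\const\int_{S>0}(\det S)^{-\theta(s+3n-1)-1}\exp\bigl(-\theta\,\Re\tr S^{-1}A\bigr)\,dS,\qquad A=1+z^*z .
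\]
The substitution $S=A^{1/2}S'A^{1/2}$ has Jacobian $(\det A)^{\theta(n-1)+1}$. It turns the integral into $\const\cdot(\det A)^{-\theta(2n+s)}$, with a finite constant when $s+n>-1$. This is \eqref{pickrell}.

The measure $\nu_X$ is bi-invariant because the Gaussian vectors are invariant. An invariant event can be approximated by an event depending on the $n\times n$ corner. After a permutation of the indices, it is equally well approximated by an event depending on the next diagonal block. The two blocks are independent, so $\nu_X$ is ergodic. The law of large numbers recovers $S$ from $z$, and $\rr_\infty$ recovers $X$ from $S$. Thus the $\nu_X$ are distinct.

Finally, a decomposition into ergodic probability measures is unique. Indeed, by Vershik's ergodic theorem (see \cite{OV}), every such measure is the weak limit of the orbital measures of almost all its points. \qed

\section{Asymptotics of the maximal particle}

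We work in case (P). Constants may depend on $\theta$ and $s$, but not on $n$, $t$ or $z$.

\subsection{Estimates for the linear statistic}
Let $\xi=\xi(z)$ be the positive root of $\xi^2+z\xi=nz$, and put $p=\xi/n\in(0,1)$. Then
\begin{equation}\label{param}
z=\frac{np^2}{1-p},\qquad \frac{dz}z=\frac{2-p}{p(1-p)}\,dp,\qquad 2\xi+z=\frac{np(2-p)}{1-p},\qquad z\xi'=\frac{1-p}{2-p}\,\xi .
\end{equation}
In particular $0\le z\xi'\le\xi/2$ and $|z^2\xi''|\le C\xi$.

\begin{lemma}\label{moments}
Let $t>0$. If $\xi(z)\ge1$, then $\E_t(Q(z)-\xi(z))^{2m}\le C_m$ for every $m\ge1$. If $\xi=\xi(t)\ge4$, then
\begin{equation}\label{mean}
\E_tQ(t)=\xi-\frac{(1-\theta)\xi+(b+\theta-1)\,t\xi'(t)+O(\sqrt\xi)}{\theta(2\xi+t)} .
\end{equation}
\end{lemma}

\begin{proof}
Put $D=Q-\xi$, so that $Q^2+zQ-nz=D(Q+\xi+z)$. Lemma \ref{loop} with $\varphi(Q)=D^{2m-1}$ gives
\begin{align*}
\theta\,\E_t\bigl[D^{2m}(Q+\xi+z)\bigr]&\le C_m\E_t\bigl[(|D|^{2m-1}+D^{2m-2})Q\bigr]\\
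&\le\theta\,\E_t[D^{2m}Q]+C_m'\E_tQ .
\end{align*}
Hence $\theta\xi\,\E_tD^{2m}\le C'_m\bigl(\xi+(\E_tD^{2m})^{1/(2m)}\bigr)$, which proves the first claim.

The function $Q(z)$ is concave, and $zQ'(z)=Y$. At $z=t$, for $0<h\le1/2$, we therefore have
\[
\frac{Q(t+ht)-Q(t)}h\le Y\le\frac{Q(t)-Q(t-ht)}h .
\]
Take expectations and use the first claim at $z=t$ and $z=t\pm ht$. This gives $\E_tY=t\xi'(t)+O(h\xi+h^{-1})$. With $h=\xi^{-1/2}$ the error is $O(\sqrt\xi)$.

Finally, Lemma \ref{loop} with $\varphi=1$ and $z=t$ reads
\[
\theta(2\xi+t)\,\E_tD+\theta\,\E_tD^2+(1-\theta)\,\E_tQ+(b+\theta-1)\,\E_tY=0 .
\]
Substituting the estimates above yields \eqref{mean}.
\end{proof}

\subsection{The limit $R\to0$}
Let $L_n(t)$ be the integral of \eqref{tilt} over $u_1>\dots>u_n>0$. Put $\tau=1/R$ and $t=\tau/n$. The substitution $1/\la_i=u_i+t$ gives
\begin{equation}\label{gap}
\B_n^{(s)}(\max X<R)=e^{-\theta\tau}L_n(t)/Z_n(s).
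\end{equation}

The parameter $s_0=1/\theta-1$ corresponds to $b=0$. So, for fixed $n$,
\[
\lim_{t\to\infty}t^{-bn}L_n(t)=L_n^0,\qquad\text{where } L_n^0=\Gamma_2(1)Z_n(s_0).
\]
Moreover,
\[
t\frac d{dt}\log\bigl(t^{-bn}L_n(t)\bigr)=b\,(\E_tQ(t)-n).
\]
We integrate this identity from $t$ to $\infty$, using \eqref{mean}. By \eqref{param},
\begin{gather*}
(n-\xi)\frac{dt}t=n\,\frac{2-p}p\,dp,\qquad \frac{\xi}{2\xi+t}\,\frac{dt}t=\frac{dp}p,\\
\frac{t\xi'}{2\xi+t}\,\frac{dt}t=\frac12\Bigl(\frac1p-\frac1{2-p}\Bigr)dp .
\end{gather*}
The error term contributes $O\bigl(\int_p^1(nr)^{-1/2}r^{-1}dr\bigr)=O((np)^{-1/2})$. Since $b+1-\theta=\theta s$, we obtain, whenever $np=\xi(t)\ge4$,
\begin{multline}\label{logL}
\log\frac{L_n(t)}{L_n^0}=bn\bigl(\log n-1+p-\log(1-p)\bigr)-\frac{bs}2\log p\\
-\frac{b(b+\theta-1)}{2\theta}\log(2-p)+O\bigl((np)^{-1/2}\bigr).
\end{multline}

Fix $\tau\ge25$ and let $n\to\infty$. Then $np\to\sqrt\tau$. By \eqref{ZP} and \eqref{barnes},
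\[
\frac{Z_n(s_0)}{Z_n(s)}=\theta^{bn}\,\frac{\Gamma_2(\theta n+1+b)}{\Gamma_2(\theta n+1)}=e^{-bn(\log n-1)}(\theta n)^{-bs/2}(1+o(1)).
\]
Insert this and \eqref{logL} into \eqref{gap}. All divergent terms cancel. Both the upper and the lower limit of the logarithm of \eqref{gap} equal
\begin{equation}\label{answer}
\log\Gamma_2(1)-\frac{bs}2\log\theta-\frac{b(b+\theta-1)}{2\theta}\log2-\theta\tau+2b\sqrt\tau-\frac{bs}4\log\tau+O(\tau^{-1/4}).
\end{equation}

It remains to identify the limit with $\Phi_s(R)$. The restrictions of $\B_n^{(s)}$ to $\{\max X<R\}$ have bounded mass by \eqref{answer}. After normalization they are the images of the law \eqref{tilt}, and $Q(t)=\tau\gamma$. By Lemma \ref{moments} and the inequality $\delta\le\gamma^2$, they are tight. The set $\{\max X=R\}$ is $\B^{(s)}$-null. Hence Proposition \ref{decomp} implies that the restrictions converge weakly to the restriction of $\B^{(s)}$.

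This proves statement (1) of Theorem \ref{max}. It also shows that, for $\tau\ge25$,
\begin{equation}\label{conc}
\int_{\{\max X<R\}}(\tau\gamma-\sqrt\tau)^{2m}\,d\B^{(s)}\le C_m\Phi_s(R).
\end{equation}

\subsection{The limit $R\to\infty$}
Let $k$ be as in statement (2). The measure $\B^{(s+2k)}$ has finite mass $\Gamma_2(\theta(s+2k+1))$. Substituting $y=v/R$ in \eqref{formula} gives
\[
\Phi_s(R)=C_{k,s}R^{-\theta k(s+k)}\int\mathcal I_R(\omega)\,d\B^{(s+2k)}(\omega),
\]
where
\[
\mathcal I_R(\omega)=\int_{1<v_1<\dots<v_k<R\ymin(\omega)}\Delta(v)^{2\theta}\prod_jv_j^b\,\zeta_\omega(v_j/R)^{2\theta}\,dv .
\]
On $[0,\ymin(\omega))$, the function $\zeta_\omega$ is positive and decreases from $1$. For $s+2l<1$, Selberg's integral in the variables $1/v_j$ gives
\[
\int_{1<v_1<\dots<v_l}\Delta(v)^{2\theta}\prod_j v_j^b\,dv=I_l .
\]
If $s+2k<1$, then $\mathcal I_R\uparrow I_k$, and monotone convergence gives the claim.

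Suppose that $s+2k=1$. Let $J(T)$ be the integral of $\Delta(v)^{2\theta}\prod_j v_j^b$ over $1<v_1<\dots<v_k<T$. Since $b+2\theta(k-1)=-1$,
\[
TJ'(T)=\int_{1<v_1<\dots<v_{k-1}<T}\Delta(v)^{2\theta}\prod_jv_j^b\,(1-v_j/T)^{2\theta}\,dv\ \uparrow\ I_{k-1}.
\]
So $J(T)\le I_{k-1}\log^+T$, and $J(T)\sim I_{k-1}\log T$. For $r>0$ and $R\ge1$, it follows that
\[
\one_{\{\ymin>r\}}\,\zeta_\omega(r)^{2\theta k}J(rR)\le\mathcal I_R(\omega)\le I_{k-1}(\log R+\log^+\ymin).
\]
By statement (1), $\log^+\ymin$ is $\B^{(s+2k)}$-integrable. Integrate, divide by $\log R$, and let first $R\to\infty$ and then $r\to0$. This proves statement (2).

The upper bounds show that $\Phi_s$ is finite. It is positive by statement (1) and monotonicity.

\subsection{A gap containing $k$ particles}
Let $s>-1$ and $\tau=1/R$. By \eqref{formula} with $y=\sqrt\tau\,v$, the measure in statement (3) equals
\[
C_{k,s}\,\tau^{\theta k(s+k)/2}\int_{\{\max X<R\}}\mathcal J(\omega)\,d\B^{(s+2k)}(\omega),
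\]
where
\[
\mathcal J(\omega)=\int_{0<v_1<\dots<v_k<\sqrt\tau}\Delta(v)^{2\theta}\prod_jv_j^b\,\zeta_\omega(\sqrt\tau\,v_j)^{2\theta}\,dv .
\]
Put $g=\sqrt\tau\,\gamma$. All particles of $\omega$ are smaller than $1/\tau$, so
\[
\exp\Bigl(-\frac{gv}{1-v/\sqrt\tau}\Bigr)\le\zeta_\omega(\sqrt\tau\,v)\le e^{-gv},\qquad 0<v<\sqrt\tau .
\]
Thus, uniformly on $\{|g-1|\le\tau^{-1/4}\}$, the quantity $\mathcal J$ tends to the Laguerre integral
\[
\int_{0<v_1<\dots<v_k}\Delta(v)^{2\theta}\prod_jv_j^be^{-2\theta v_j}\,dv=(2\theta)^{-\theta k(s+k)}\prod_{j=1}^k\frac{\Gamma(\theta j)\Gamma(\theta(s+j))}{\Gamma(\theta)} .
\]
By \eqref{conc}, the complement of this event has conditional probability $O(\tau^{-m/2})$ for every $m$. On the complement, $\mathcal J\le C\tau^{\theta k(s+k)/2}$, so it is negligible. Inserting the value of $C_{k,s}$ gives statement (3), and completes the proof of Theorem \ref{max}. \qed

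\appendix
\section{Construction of the measures and proof of Proposition \ref{consis}}

The consistency computation is a version of Hua's; for finite measures see \cite{N,BO,AN}. We need its explicit form.

Fix $\kappa\in\W_n$ with distinct entries. The vectors $\la\in\W_{n+1}$ that strictly interlace $\kappa$ are parametrized by $a\in\R$ and $r_1,\dots,r_n>0$ through
\begin{equation}\label{border}
\frac{\prod_i(z-\la_i)}{\prod_j(z-\kappa_j)}=z-a-\sum_j\frac{r_j}{z-\kappa_j}.
\end{equation}
Expansion at infinity gives
\begin{equation}\label{traces}
p_1(\la)=p_1(\kappa)+a,\qquad p_2(\la)=p_2(\kappa)+a^2+2\sum_j r_j .
\end{equation}
We also have $\prod_jr_j=\Delta(\kappa)^{-2}\prod_{i,j}|\la_i-\kappa_j|$ and $da\,dr=\Delta(\la)\Delta(\kappa)^{-1}d\la$. By \eqref{DA},
\begin{equation}\label{joint}
\Delta(\la)^{2\theta}\,d\la\;\Lambda(\la,d\kappa)=\frac{\Gamma(\theta(n+1))}{\Gamma(\theta)^{n+1}}\,\Delta(\kappa)^{2\theta}\prod_jr_j^{\theta-1}\,da\,dr\,d\kappa .
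\end{equation}
We multiply \eqref{joint} by $\prod_iw_{n+1,s}(\la_i)$ and factor the result. Below, $p_1$ and $p_2$ stand for $p_1(\kappa)$ and $p_2(\kappa)$, and expectations are conditional on $\kappa$.

\subsection{Case (P)}
Put $\sigma=\prod\la_i/\prod\kappa_j$ and $r_j=\sigma\kappa_j^2g_j$. The value and the logarithmic derivative of \eqref{border} at $z=0$ give
\[
a=\sigma\Bigl(1+\sum_j g_j\kappa_j\Bigr),\qquad \sum_i\la_i^{-1}=\sum_j\kappa_j^{-1}+\sigma^{-1}+\sum_j g_j .
\]
Therefore
\[
\prod_iw_{n+1,s}(\la_i)\prod_jr_j^{\theta-1}\,da\,dr=\prod_jw_{n,s}(\kappa_j)\cdot\sigma^{-\theta(s+n+1)-1}e^{-\theta/\sigma}\prod_jg_j^{\theta-1}e^{-\theta g_j}\,d\sigma\,dg .
\]
For $s+n+1>0$, integration in $\sigma$ and $g$ produces, together with the constant in \eqref{joint}, exactly the ratio $Z_{n+1}(s)/Z_n(s)$ from \eqref{ZP}.

Given $\kappa$, the variables $\sigma,g_1,\dots,g_n$ are independent, with $\E g_j=1$ and $\E\sigma=n^{-1}+O(n^{-2})$. Put $V_n=1+p_1/n$. By \eqref{traces}, for large $n$,
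\begin{equation}\label{super}
\E[V_{n+1}\mid\la^{(n)}]\le(1+Cn^{-2})V_n .
\end{equation}

\subsection{Case (H)}
Put
\[
r_j=(1+\kappa_j^2)t_j,\qquad T=\sum_j t_j,\qquad a=\sum_j t_j\kappa_j+(1+T)h.
\]
At $z=i$, formula \eqref{border} gives
\[
\frac{\prod_i(1+i\la_i)}{\prod_j(1+i\kappa_j)}=(1+T)(1+ih).
\]
By interlacing, the principal arguments satisfy the corresponding additive relation. Therefore
\begin{multline*}
\prod_iw_{n+1,s}(\la_i)\prod_jr_j^{\theta-1}\,da\,dr\\
=\prod_jw_{n,s}(\kappa_j)\cdot w_{n+1,s}(h)\,(1+T)^{-2\Re s-2\theta n-1}\prod_jt_j^{\theta-1}\,dh\,dt .
\end{multline*}
For $2\Re s+\theta n+1>0$, the beta integrals of Dirichlet and Cauchy give \eqref{ZH}.

Given $\kappa$, the variable $h$ is independent of $t$. It has mean $\Im s/(\Re s+\theta n)$ and, for large $n$, bounded second moment. We may write $t_j=g_j/g_0$ with independent gamma variables, where $g_j$ has shape $\theta$ and $g_0$ has shape $2\Re s+\theta n+1$. Hence $\E t_j=n^{-1}+O(n^{-2})$, and $\E(\sum_j t_j\kappa_j)^2\le Cn^{-2}(p_1^2+p_2)$. Put $V_n=1+(p_1^2+p_2)/n^2$. Then
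\[
\E a=p_1\bigl(n^{-1}+O(n^{-2})\bigr)+O(n^{-1}),\qquad \E a^2=O(V_n),\qquad \E\sum_j r_j=p_2/n+O(V_n).
\]
By \eqref{traces},
\[
\E\bigl[p_1(\la)^2+p_2(\la)\bigr]=(1+2/n)(p_1^2+p_2)+O(V_n),
\]
so \eqref{super} holds again.

\subsection{Conclusion of the proof}
In both cases we have found, for large $n$, probability kernels $\Pi_n$ such that
\[
\M_{n+1}^{(s)}(d\la)\,\Lambda(\la,d\kappa)=\M_n^{(s)}(d\kappa)\,\Pi_n(\kappa,d\la).
\]
Start from one measure $\M_{n_0}^{(s)}$, apply the kernels $\Pi_n$ upwards and the kernels $\Lambda$ downwards. This defines $\M^{(s)}$, which is determined by its projections.

If $s>-1$ in case (P), or $\Re s>-1/2$ in case (H), we may take $n_0=0$, and the total mass is $1/Z_0(s)$. Otherwise the density of $\M_n^{(s)}$ is not integrable as $\la_1\to\infty$.

Given a row with large index, \eqref{super} shows that $V_n\prod_{j<n}(1+Cj^{-2})^{-1}$ is a nonnegative supermartingale. Hence $\sup_nV_n<\infty$ almost everywhere. In case (P) we combine this with $p_2\le p_1^2$.

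Finally, in case (H) with $\Re s>1/2$, each $V_n$ is integrable, because $\Delta(\la)^2\le\prod_i(1+\la_i^2)^{n-1}$. By \eqref{super}, the integrals are bounded in $n$. \qed

\end{document}
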